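\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{informaltheorem}{Informal Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\oint}{\opt_{\mathrm{int}}}
\renewcommand{\oint}{\opt_{\mathrm{int}}}
\newcommand{\opost}{\opt_{\mathrm{post}}}
\newcommand{\odom}{\opt_{\mathrm{dom}}}

\begin{document}
\title{Optimal Mechanism Design for Correlated Bidders:\\ When Revenue Reduces to Welfare Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when revenue maximization reduces to welfare maximization if the bidders' types are correlated. Under Bayesian incentive compatibility it does. Given a welfare algorithm for arbitrary feasibility constraints, we compute an exactly Bayesian incentive compatible, interim individually rational mechanism that earns a $1-\epsilon$ fraction of the optimal revenue. Cai, Daskalakis and Weinberg gave a polynomial-time reduction for independent bidders; for correlated bidders their algorithms enumerate all type profiles. Our reduction needs only oracle access to the prior and a basis for the bidders' beliefs. Both are available for every mixture of product distributions and every hidden Markov model. A second reduction achieves ex-post individual rationality without a basis, provided that distinct types have polynomially separated valuations.

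Under dominant strategies the reduction fails, and we find the exact order of the loss. For $m$ correlated additive bidders with downward-closed constraints, the best approximation factor achievable in polynomial time is $\Theta(\log m)$. The lower bound is unconditional in the oracle model, and holds even for single-parameter bidders whose welfare problem is trivial.

All running times are polynomial in the total number of types, although the prior may have exponentially large support.
\end{abstract}

\section{Introduction}

A seller has some items, constraints on how they can be allocated, and a prior over the types of $m$ bidders. She wants to maximize her expected revenue. For one item and independent bidders, Myerson~\cite{Mye81} showed that she should maximize virtual welfare. Cai, Daskalakis and Weinberg~\cite{CDW12} extended this principle to many items and arbitrary constraints: any algorithm that maximizes welfare can be turned into a nearly revenue-optimal mechanism, in time polynomial in the number of types.

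Both results assume independent bidders, and many markets violate this assumption:
\begin{enumerate}
\item Advertisers' values rise and fall together with the quality of an impression, which the seller may not observe.
\item Firms bidding for licenses face a common state of demand.
\item The neighbors of a proposed public project have related values for it.
\end{enumerate}
For correlated bidders, \cite{CDW12} shows that it suffices to consider distributions over \emph{second-order VCG allocation rules}. The algorithms given there for such rules enumerate the support of the prior, which can be exponential in $m$.

The full-extraction theorem of Cr\'emer and McLean~\cite{CM88} does not close this gap. It requires that no type's belief be a convex combination of the other types' beliefs. If the bidders are independent given a hidden binary state, this fails as soon as a bidder has three types. Full extraction also uses bets that can leave a truthful bidder with a loss.

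\paragraph{Optimal Mechanism Design for Correlated Bidders.} We study the following problem, for three standard classes of mechanisms.

\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Correlated Mechanism Design Problem.} The input is a list of types for each bidder, oracle access to a joint prior, and an algorithm for maximizing welfare. The output is a mechanism whose revenue is as close as possible to the best in its class. Finding and running it should take time polynomial in the total number $N$ of types.
\end{minipage}}\medskip

The first class is that of~\cite{CDW12}: Bayesian incentive compatible (BIC) and interim individually rational (IR) mechanisms. For this class the algorithm also receives a \emph{spanning set} for each bidder. This is a short list of profiles of the other bidders that exhibits all linear dependencies among her possible beliefs.

\begin{informaltheorem}
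For arbitrary feasibility constraints and arbitrary correlation, given spanning sets, there is a fully polynomial randomized scheme that outputs an exactly BIC, interim IR mechanism with a $1-\epsilon$ fraction of the optimal revenue. For mixtures of product distributions and hidden Markov models, the oracles and the spanning sets can be computed from the description of the prior.
\end{informaltheorem}

Independent bidders are a special case. As with Cr\'emer and McLean, the payments of this mechanism can be very large. The second class excludes such payments: each bidder pays between zero and her value for the outcome.

\begin{informaltheorem}
Suppose that the seller can allocate nothing, and that distinct types of a bidder have valuations at relative distance at least $\gamma$. For arbitrary correlation, oracle access alone suffices to compute an exactly BIC, ex-post IR mechanism with a $1-\epsilon$ fraction of the optimal revenue, in time polynomial in $N$, $1/\epsilon$ and $1/\gamma$.
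\end{informaltheorem}

Both algorithms also estimate the optimal revenue. For that task neither the spanning sets nor the dependence on $1/\gamma$ can be dropped (Proposition~\ref{prop:needed}).

\paragraph{Dominant Strategies.} The third class consists of dominant-strategy incentive compatible (DSIC), ex-post IR mechanisms. Constant-factor approximations are known here for one item and for matroids. We show that none exists in general.

\begin{informaltheorem}
For correlated additive bidders with downward-closed constraints, an $O(\log m)$-approximation to the optimal DSIC revenue can be found in polynomial time. A DSIC mechanism that improves on this by more than a constant factor needs $m^{\Omega(\log m/(\log\log m)^2)}$ queries to the prior, even when $N$ is polynomial in $m$.
\end{informaltheorem}

The hard instances satisfy the hypothesis of the second theorem with $1/\gamma$ polynomial in $m$. So on the same inputs, with the same oracle, a BIC mechanism can efficiently earn almost the entire DSIC optimum, and a DSIC mechanism cannot.

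\subsection{Related Work}

\subsubsection{Structural Results}
Cr\'emer and McLean~\cite{CM88} and McAfee and Reny~\cite{MR92} give conditions for full surplus extraction. Farinha Luz~\cite{FL13} studies the optimal revenue when beliefs are linearly dependent. The observation that interim IR payments matter only through the span of the beliefs comes from this literature.

Fu, Liaw, Lu and Tang~\cite{FLLT18} show that, under ex-post IR, BIC mechanisms can earn unboundedly more than DSIC ones. So approximations to the DSIC optimum say little about the BIC optimum. Dobzinski and Shaulker~\cite{DS22} point out that no simple auction is known to approximate the optimal interim IR revenue.

\subsubsection{Algorithmic Results}
For independent bidders, the reduction of~\cite{CDW12} has additive error and is $\epsilon$-BIC. It was extended to general valuations in~\cite{CDW13}. The transformations of~\cite{DHKN17,COVZ21} make such mechanisms exactly BIC. They replace each bidder's type by a surrogate with the same marginal distribution. This preserves a product prior, but not a correlated one.

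For correlated bidders, Dobzinski, Fu and Kleinberg~\cite{DFK11} compute optimal mechanisms in time polynomial in the support of the prior. They ask what is possible for several items in the oracle model of Ronen and Saberi~\cite{RS02}. In that model, Ronen's lookahead auction~\cite{Ron01} earns half of the single-item DSIC optimum. Its generalizations earn a fraction approaching $e/(e+1)$~\cite{DFK11,CHLW11}, and their analysis is tight~\cite{DU18}. Chawla, Fu and Karlin~\cite{CFK14} extend the factor $1/2$ to matroids. We know of no earlier polynomial-time constant-factor guarantee against either Bayesian optimum for general correlated priors, even with one item.

\subsection{Our Approach and Intermediate Results}
Exact incentive compatibility seems to require exact expectations over exponentially many profiles. The way around this is to describe a mechanism by its outcomes and its \emph{ex-post utilities}, rather than its payments. The outcome then enters the constraint between types $A$ and $B$ only through the difference $v_A-v_B$. Sampling errors shrink in proportion to this difference, however close the two types are.

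Mixing in a strictly truthful mechanism absorbs these errors; this device is used, for example, in~\cite{NST12}. The utilities, which may be badly conditioned, are handled exactly by a linear program over the spanning sets. Section~\ref{sec:tools} develops these tools and Section~\ref{sec:revenue} applies them.

Section~\ref{sec:dominant} treats dominant strategies. We force a bidder's allocation to be almost independent of the low-order digits of her bid, and we share a secret price among many bidders. Both ideas appear in Dobzinski and Uziely~\cite{DU18}. The resulting problem resembles the hat puzzles of~\cite{AFG05}.

The main step is to construct such a puzzle whose value is either constant or nearly zero, depending on one hidden bit. Learning the bit takes almost logarithmically many nested searches, each of polynomial length.

\section{Preliminaries and notation}

Bidder $i$ has a finite type set $T_i$. We regard these sets as disjoint and put $N=\sum_i|T_i|$. There is a finite set $O$ of outcomes, and each type $A$ has a valuation $v_A:O\to\mathbb{Q}_{\ge0}$ that we can evaluate. Distinct types may have the same valuation. Bidders are quasi-linear and risk-neutral. For $f:O\to\mathbb{R}$, write $\Delta(f)=\max f-\min f$.

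The \emph{welfare oracle} takes rational coefficients $(c_A)$ of either sign and returns an outcome maximizing $\sum_A c_Av_A(o)$. In the \emph{additive setting} of~\cite{CDW12}, an outcome is a feasible assignment of items to bidders and each $v_A$ is a vector of item values. The oracle is then one call to the VCG allocation rule, with virtual bid $\sum_{A\in T_i}c_Av_A$ for bidder $i$.

The prior $\mathcal D$ is any distribution on $\prod_iT_i$. For $A\in T_i$, let $\pi(A)=\Pr[t_i=A]>0$. The \emph{belief} of $A$ is $\beta_A(w)=\Pr[t_{-i}=w\mid t_i=A]$. We are given the numbers $\pi(A)$. A \emph{query} to the prior either evaluates $\mathcal D(t)$ at one profile or draws a sample from some $\beta_A$. Polynomially many queries give the conditional distribution of any constant number of bidders given the rest, as used in~\cite{DFK11}.

\begin{definition}
The \emph{likelihood vector} of $w\in T_{-i}$ is $(\beta_A(w))_{A\in T_i}$. A \emph{spanning set} for bidder $i$ is a set of at most $|T_i|$ profiles $w$ whose likelihood vectors span all of her likelihood vectors.
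\end{definition}

Spanning sets always exist. For independent bidders, any one profile of positive probability is a spanning set.

We call a mechanism \emph{ex-post IR} if, in every run, each bidder pays between $0$ and her reported value for the outcome. It is \emph{DSIC} if truthful reporting maximizes expected utility, over the mechanism's coins, against every $w\in T_{-i}$, including those of probability zero. The three benchmarks are:
\begin{itemize}
\item $\oint$, the optimal revenue of BIC, interim IR mechanisms, with unrestricted payments;
\item $\opost$, the optimal revenue of BIC, ex-post IR mechanisms;
\item $\odom$, the optimal revenue of DSIC, ex-post IR mechanisms.
\end{itemize}
All three allow randomization.

\emph{Polynomial time} means polynomial in $N$, the number of items, the bit complexity of values and probabilities, $1/\epsilon$ and $\log(1/\eta)$, where $\eta$ is the failure probability. Oracle calls have unit cost. The bound covers both finding the mechanism and running it. Logarithms are to base 2.

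\section{Algorithms for Second-Order Reduced Forms}\label{sec:tools}

\subsection{Approaching a Polytope}
Suppose that each profile $t$ has a compact set of available \emph{choices}, such as outcomes. A \emph{rule} $M$ makes a random choice $M(t)$ at each profile. A \emph{statistic} is a triple $(A,B,\phi)$, where $A,B\in T_i$ for some $i$ and $\phi$ maps choices to $[0,1]$. Its value under $M$ is
\[
\E_{w\sim\beta_A}\,\phi(M(B,w)).
\]
The entries of the second-order reduced form of~\cite{CDW12} are statistics. The next lemma is an instance of Blackwell approachability~\cite{Bla56}.

\begin{lemma}\label{lem:approach}
Fix $d$ statistics, and let $y(M)\in[0,1]^d$ be their values. Suppose that at each profile we can maximize any linear combination of their functions $\phi$ in polynomial time. Let $Q\subseteq[0,1]^d$ be the projection of a polyhedron given by explicit rational inequalities.

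There is an algorithm, running in time polynomial also in $d$, $1/\theta$ and the size of these inequalities, that either fails or returns a rule $M$ and a point of the polyhedron. Let $z\in Q$ be the projection of this point. With probability at least $1-\eta$:
\begin{enumerate}
\item if the algorithm returns, then $\|y(M)-z\|_\infty\le\theta$;
\item if some rule $M^*$ has $y(M^*)\in Q$, then the algorithm returns.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the $r$-th statistic be $(A_r,B_r,\phi_r)$, belonging to bidder $i_r$. For $c\in\mathbb{Q}^d$,
\[
c\cdot y(M)=\sum_t\ \E\sum_{r:\,B_r=t_{i_r}}c_r\,\beta_{A_r}(t_{-i_r})\,\phi_r(M(t)).
\]
So $c\cdot y$ is maximized by the rule $M_c$ that maximizes the inner sum at each profile. Running $M_c$ takes $d$ evaluations of the prior and one maximization.

Fail if $Q$ is empty. Otherwise let $K=\lceil8d/\theta^2\rceil$ and $c^1=0$. For $\tau=1,\dots,K$ do the following.
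\begin{enumerate}
\item Estimate $y(M_{c^\tau})$ by sampling. Call the estimate $\hat y^\tau$.
\item Find $z^\tau\in Q$ minimizing $c^\tau\cdot z$. Use a basic solution, so that its bit complexity does not depend on $c^\tau$.
\item Set $c^{\tau+1}=c^\tau+z^\tau-\hat y^\tau$.
\end{enumerate}
Fail if $\|c^{K+1}\|_2^2>2dK$. Otherwise return the uniform mixture of the rules $M_{c^\tau}$ and the average of the solutions found in Step~2.

By Hoeffding's inequality, polynomially many samples make every coordinate of every estimate accurate to within $1/(2K)$, with probability $1-\eta$. Assume this. If the algorithm returns, then
\[
\|y(M)-z\|_\infty\le\frac{\|c^{K+1}\|_2}{K}+\frac1{2K}\le\theta .
\]
Now suppose that $y(M^*)\in Q$. Then $c^\tau\cdot z^\tau\le c^\tau\cdot y(M^*)\le c^\tau\cdot y(M_{c^\tau})$. Since $\|c^\tau\|_1\le dK$, it follows that $c^\tau\cdot(z^\tau-\hat y^\tau)\le d/2$. Each round therefore increases $\|c\|_2^2$ by at most $2d$, and the algorithm returns.
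\end{proof}

\subsection{Strict Incentives}

\begin{lemma}\label{lem:strict}
There is a polynomial-time, DSIC, ex-post IR mechanism in which a bidder of type $A$ who reports $B$ loses at least $\Delta(v_A-v_B)/(2N^2)$ in expectation, whatever the others report.
\end{lemma}

\begin{proof}
Choose uniformly an ordered pair $(C,C')$ of types belonging to the same bidder. Let $o^+$ maximize $v_C-v_{C'}$ and let $o^-$ minimize it. Put $g_A=v_A(o^+)-v_A(o^-)$ and $q=(g_C+g_{C'})/2$. This bidder gets whichever of two offers her reported type prefers: $o^+$ at price $\max(q,0)$, or $o^-$ at price $\max(-q,0)$. The others pay nothing.

One offer is free and values are nonnegative, so the mechanism is ex-post IR. No bidder can gain by lying. Since $g_C-g_{C'}=\Delta(v_C-v_{C'})$, type $C$ prefers the first offer by half of this amount, and $C'$ prefers the second by the same margin. The pair $(A,B)$ is chosen with probability at least $1/N^2$.
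\end{proof}

\subsection{Computing Spanning Sets}
A \emph{matrix-product prior} has the form
\[
\mathcal D(t)=P_1(t_1)P_2(t_2)\cdots P_m(t_m),
\]
where the $P_i(A)$ are explicit nonnegative matrices. The first factor is a row and the last is a column. This class contains mixtures of product distributions (use diagonal matrices), hidden Markov models, and explicitly listed priors.

\begin{lemma}\label{lem:span}
For matrix-product priors, the numbers $\pi(A)$, the answers to queries, and spanning sets can all be computed in polynomial time.
\end{lemma}

\begin{proof}
Replacing $P_j(t_j)$ by $\sum_{A\in T_j}P_j(A)$ sums out bidder $j$. This gives all marginals, and lets us sample one coordinate at a time.

For spanning sets we use the standard basis computation for automata~\cite{Tze92}. For $j=1,\dots,i-1$, maintain prefixes $(t_1,\dots,t_j)$ whose row vectors $P_1(t_1)\cdots P_j(t_j)$ form a basis for the span of all such vectors. To advance $j$, extend each prefix by every type and keep a basis. Do the same for suffixes.

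The likelihood vector of $w$ is bilinear in its prefix vector and its suffix vector. So the pairs of a kept prefix and a kept suffix span all likelihood vectors. Keep a basis among them.
\end{proof}

\section{Revenue-Maximizing Mechanisms}\label{sec:revenue}

\begin{theorem}\label{thm:interim}
For every outcome set and every prior, given the welfare oracle, queries to the prior and spanning sets, a polynomial-time algorithm outputs a mechanism that, with probability at least $1-\eta$, is exactly BIC, is interim IR, and has revenue at least $(1-\epsilon)\oint$.
\end{theorem}

\begin{proof}
\emph{A linear description.} For any mechanism with outcome rule $o(\cdot)$ and payments $p_i(\cdot)$, let $u_i(t)=\E[v_{t_i}(o(t))-p_i(t)]$. For $A,B\in T_i$ define
\[
a_A=\E_{w\sim\beta_A}v_A(o(A,w)),\qquad
y_{AB}=\E_{w\sim\beta_A}(v_A-v_B)(o(B,w)),\qquad
U_{AB}=\sum_w\beta_A(w)u_i(B,w).
\]
Type $A$ gets utility $U_{AB}+y_{AB}$ from reporting $B$. So the mechanism is BIC and interim IR with revenue at least $R$ exactly when
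\begin{equation}\label{eq:lp}
U_{AA}\ge U_{AB}+y_{AB},\qquad U_{AA}\ge0,\qquad\sum_A\pi(A)(a_A-U_{AA})\ge R .
\end{equation}
The last sum is over all types of all bidders.

For each $B\in T_i$, the vector $(U_{AB})_{A\in T_i}$ is a linear combination of likelihood vectors. It can therefore be reproduced exactly by a function $u_i(B,\cdot)$ supported on the spanning set.

Let the choices at each profile be the outcomes. Rescale $a_A$ and $y_{AB}$ affinely to $[0,1]$, using the ranges of $v_A$ and $v_A-v_B$. They then become statistics; a quantity whose range is a single point is a known constant. Linear combinations are maximized by one call to the welfare oracle.

Let $Q_R$ be the set of rescaled vectors $(a,y)$ in the unit cube for which~\eqref{eq:lp} holds with some functions $u_i$ supported on the spanning sets. This is the projection of an explicit polyhedron. It contains the statistics of some rule whenever $R\le\oint$.

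\emph{The search.} Let $G=\max_A\pi(A)\Delta(v_A)$, attained by a type $A$. Offer that bidder the outcome minimizing $v_A$ for free, or the outcome maximizing $v_A$ at price $\Delta(v_A)$. This shows that $G\le\opost\le\oint$. If $G=0$, all valuations are constant and~\eqref{eq:lp} can be solved directly. So assume $G>0$.

Put $\delta=\epsilon/3$ and $\theta=\delta/(2N^2)$. Run a binary search for $R$ between $0$ and $1+\sum_A\pi(A)\max v_A$, to precision $\delta G$. At each step apply Lemma~\ref{lem:approach} to $Q_R$, dividing the failure probability among the steps. A failure at $R$ shows that $R>\oint$. So we obtain a number $R\ge\oint-\delta G$, a rule $M$, and a solution $(a,y,u)$ of~\eqref{eq:lp}. The true statistics $a',y'$ of $M$ satisfy
\[
|a'_A-a_A|\le\theta\,\Delta(v_A),\qquad|y'_{AB}-y_{AB}|\le\theta\,\Delta(v_A-v_B).
\]

\emph{The mechanism.} With probability $1-\delta$, choose $o=M(t)$ and charge bidder $i$ the amount $v_{t_i}(o)-u_i(t)$. With probability $\delta$, run the mechanism of Lemma~\ref{lem:strict}.

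In the first branch the numbers $U_{AB}$ are exactly those of the solution. So this branch is interim IR, and type $A$ gains at most $\theta\Delta(v_A-v_B)$ in it by reporting $B$. In the second branch she loses at least $\Delta(v_A-v_B)/(2N^2)$. Since $\theta=\delta/(2N^2)$, the mixture is exactly BIC. Its revenue is at least
\[
(1-\delta)(R-\theta NG)\ge(1-\delta)(1-2\delta)\,\oint\ge(1-\epsilon)\,\oint.\qedhere
\]
\end{proof}

In the additive setting, $M$ is a distribution over the second-order VCG allocation rules of~\cite{CDW12}. Combining the theorem with Lemma~\ref{lem:span} removes every assumption about access to the prior.

\begin{corollary}
For explicitly given matrix-product priors, including all mixtures of product distributions, the guarantee of Theorem~\ref{thm:interim} holds given only the welfare oracle.
\end{corollary}

We turn to ex-post IR. Write $\|v\|=\max_ov(o)$. An instance is \emph{$\gamma$-separated} if some outcome has value zero for all types, and
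\[
\Delta(v_A-v_B)\ge\gamma(\|v_A\|+\|v_B\|)
\]
for all distinct types $A,B$ of the same bidder. For one item this says that distinct values differ by a factor of $1+\Omega(\gamma)$. The range of the values is not restricted.

\begin{theorem}\label{thm:expost}
For every $\gamma$-separated instance and every prior, given the welfare oracle and queries to the prior, an algorithm running in time polynomial also in $1/\gamma$ outputs a mechanism that, with probability at least $1-\eta$, is exactly BIC, is ex-post IR, and has revenue at least $(1-\epsilon)\opost$.
\end{theorem}

\begin{proof}
Let a choice at $t$ be a pair $(o,p)$ with $0\le p_i\le v_{t_i}(o)$ for all $i$. Use the statistics
\[
V_{AB}=\E_{w\sim\beta_A}v_A(o(B,w)),\qquad P_{AB}=\E_{w\sim\beta_A}p_i(B,w),
\]
divided by $\|v_A\|$ and $\|v_B\|$ respectively. Those with divisor zero are identically zero.

To maximize a linear combination, set $p_i=v_{t_i}(o)$ if the coefficient of $p_i$ is positive, and $p_i=0$ otherwise. What remains is a linear combination of valuations, which the welfare oracle maximizes.

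Define $Q_R$ by $V_{AA}-P_{AA}\ge V_{AB}-P_{AB}$ and $\sum_A\pi(A)P_{AA}\ge R$. Search for $R$ as before, with $\delta=\epsilon/3$ and $\theta=\delta\gamma/(6N^2)$. Under the resulting rule, type $A$ gains at most
\[
\theta(3\|v_A\|+\|v_B\|)\le\frac{\delta\,\Delta(v_A-v_B)}{2N^2}
\]
by reporting $B$. So mixing in Lemma~\ref{lem:strict} with probability $\delta$ makes the mechanism exactly BIC. Both branches are ex-post IR. The zero outcome gives $\Delta(v_A)=\|v_A\|$, so the revenue calculation is unchanged.
\end{proof}

In both theorems the final $R$ is within a factor $1\pm\epsilon$ of the optimum. The next proposition, proved in Appendix~\ref{app:needed}, shows that such an estimate is impossible without the hypotheses.

\begin{proposition}\label{prop:needed}
There are single-item instances with $N=O(m)$ for which the following hold.
\begin{enumerate}
\item Without spanning sets, distinguishing $\oint=1$ from $\oint=3/2$ takes $\Omega(2^m)$ queries.
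\item Distinguishing $\opost\le3+o(1)$ from $\opost\ge7/2-o(1)$ takes $\Omega(1/\gamma)$ queries, on $\gamma$-separated instances with $\gamma=\Theta(2^{-m})$.
\end{enumerate}
\end{proposition}

\section{Dominant Strategies}\label{sec:dominant}

\begin{theorem}\label{thm:upper}
In the additive setting with downward-closed constraints, given the welfare oracle and queries to the prior, a polynomial-time, DSIC, ex-post IR mechanism earns $\Omega(1/\log m)\cdot\odom$.
\end{theorem}

This combines the lookahead idea of~\cite{Ron01} with the standard device of a random price scale. The proof is in Appendix~\ref{app:upper}.

For the lower bound, a \emph{project setting} has its bidders partitioned into groups. Each bidder has a single value for being served. A set of bidders can be served if and only if it lies within one group. This is an additive, downward-closed setting, and welfare is maximized by comparing the groups' totals.

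\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, for infinitely many $m$, there is an $m^{-O(1)}$-separated project setting with $m$ bidders and $N=m^{O(1)}$ types that has the following property. Suppose that a randomized algorithm implements a DSIC, ex-post IR mechanism for every prior, using at most $m^{c\log m/(\log\log m)^2}$ queries in total. Then on some prior it earns only $O(1/\log m)\cdot\odom$.
\end{theorem}

The algorithm's computation time is not restricted. The source of the hardness is the following game.

\begin{definition}
A \emph{guessing game} has $M$ players, a finite abelian group $\Omega_g$ for each player $g$, and a distribution $\mu$ on $\Omega=\prod_g\Omega_g$. Each $\omega$ in the support of $\mu$ has a set $J(\omega)$ of \emph{winners}.

A \emph{strategy} is a family of functions $f_g(\omega_{-g})\ge0$ with $\sum_gf_g(\omega_{-g})\le1$ for every $\omega\in\Omega$. Its \emph{value} is
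\[
\E_{\omega\sim\mu}\sum_{g\in J(\omega)}f_g(\omega_{-g}).
\]
A strategy is \emph{informed} if, whenever $f_g(\omega_{-g})>0$, some point in the support extends $\omega_{-g}$, and all such points have the same set of winners, which contains $g$.
\end{definition}

\begin{proposition}\label{prop:game}
For every large $n$ there are groups $\Omega_g$ and a distribution $\mu$, with $M\le2^n$ and $|\Omega_g|=2^{O(n)}$, and two distributions \textsc{Yes} and \textsc{No} over maps $J$, with the following properties.
\begin{enumerate}
\item The number $|J(\omega)|$ is positive and is the same for all $J$ and $\omega$.
\item For $J$ drawn from \textsc{Yes}, the best informed strategy has expected value at least $1/2$.
\item For every $J$ in the support of \textsc{No}, every strategy has value at most $1/n^2$.
\item An algorithm that evaluates $J$ at $Q$ points distinguishes \textsc{Yes} from \textsc{No} with advantage at most $Q\cdot2^{-\Omega(n^2/\log^2n)}$.
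\end{enumerate}
\end{proposition}

We construct the game in Appendix~\ref{app:game}. Here we turn it into an auction. Each player becomes a group, and a bidder's value will be predictable from the other bids only when her group is a winner.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{The instance.} Let $n_0=8^n$ and $H=Mn^2$. Each player $g$ becomes a group of $n_0$ bidders. The type of a bidder $j$ in this group has three parts:
\begin{itemize}
\item a \emph{level} $\ell_j\in\{0,\dots,n\}$;
\item a \emph{counter} in $[H]$;
\item a \emph{share} in $\Omega_g$.
\end{itemize}
Her value is $2^{\ell_j}(1+\varphi)$, where $\varphi\in[0,1)$ enumerates the pairs (counter, share) in equal steps, with the counter most significant.

One more bidder forms a group of her own and has value $\sigma\in\{0,\dots,n\}$. Thus $n=\Theta(\log m)$, $N=m^{O(1)}$, and the instance is $m^{-O(1)}$-separated. At any profile, let $\omega_g$ be the sum of the shares in group $g$.

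The prior draws $\omega\sim\mu$, and draws the shares of each group uniformly subject to their sum. Counters are independent and uniform. Levels are independent with $\Pr[\ell_j\ge a]=2^{-a}$ for $0\le a\le n$. Finally,
\begin{equation}\label{eq:sigma}
\sigma=\sum_{g\in J(\omega)}\ \sum_{j\in g}\ell_j\pmod{n+1}.
\end{equation}

The marginals $\pi$ do not depend on $J$, and each single bidder's type is independent of $\omega$. For the extra bidder this uses property~1. So every query to the prior can be answered with one evaluation of $J$: for a sample, first draw $\omega\sim\mu$ and evaluate $J(\omega)$.

We will use two bounds. Put
\[
Y_g=\sum_{j\in g}2^{\ell_j},\qquad Y'_g=2^n\,|\{j\in g:\ell_j=n\}|.
\]
Their means are $n_0(n/2+1)$ and $n_0$, and their variances are at most $n_04^n$. The expected maximum of $M$ such variables exceeds their mean by at most $\sqrt{Mn_04^n}\le n_0$. Hence
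\begin{equation}\label{eq:max}
\E\max_gY_g\le nn_0,\qquad\E\max_gY'_g\le2n_0 .
\end{equation}

\emph{Revenue under \textsc{Yes}.} Let $f$ be an informed strategy. Select group $g$ with probability $f_g(\omega_{-g})$. If $g$ is selected, then $\omega_{-g}$ determines a set of winners containing $g$. For each $j\in g$, solve~\eqref{eq:sigma} for $\ell_j$ using this set and the other bids, and offer $j$ service at price $2^{\ell_j}$.

Neither the probability of the offer nor its price depends on $j$'s bid. So the mechanism is DSIC and ex-post IR. Under truthful bidding every level is recovered correctly and every offer is accepted. The revenue is $n_0(n/2+1)$ times the value of $f$. Therefore $\E[\odom]\ge nn_0/4$.

\emph{Revenue under \textsc{No}.} Fix a DSIC, ex-post IR mechanism. Let $x_j(t)$ be the probability that $j$ is served. It is nondecreasing in $j$'s value. At most one group is served, so for all weights $e_j\ge0$ and at every profile,
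\begin{equation}\label{eq:one}
\sum_je_jx_j(t)\le\max_g\sum_{j\in g}e_j .
\end{equation}

First consider a bidder $j$ in a group that is not a winner. Condition on everything except $\ell_j$. Her level does not appear in~\eqref{eq:sigma}, so it keeps its original distribution.

Let $v^{(a)}=2^a(1+\varphi)$ and $x^{(a)}$ be her value and allocation at level $a$, with $x^{(-1)}=0$. Incentive compatibility and IR bound her payment at level $\ell$ by $\sum_{a\le\ell}v^{(a)}(x^{(a)}-x^{(a-1)})$. Since $v^{(a)}\Pr[\ell_j\ge a]\le2$, her expected payment is at most
\[
2x^{(n)}=2\,\E\big[2^n\mathbf 1\{\ell_j=n\}\,x_j\big].
\]
By~\eqref{eq:max} and~\eqref{eq:one}, these bidders pay at most $4n_0$ in total.

Now consider the winners. For every $\omega\in\Omega$, let $\E_\omega$ denote expectation when shares, counters and levels are drawn as above given $\omega$, but $\sigma$ is uniform and independent. Let $\underline x_j$ be the minimum of $x_j$ over $j$'s share, with everything else fixed. Define
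\[
f_g=\frac1{nn_0}\sum_{j\in g}\E_\omega\big[2^{\ell_j}\underline x_j\big].
\]
The function $\underline x_j$ ignores $j$'s share, and the other shares in her group are uniform whatever $\omega_g$ is. So $f_g$ depends only on $\omega_{-g}$. By~\eqref{eq:max} and~\eqref{eq:one}, $\sum_gf_g\le1$ for every $\omega$. Thus $f$ is a strategy, and its value is at most $1/n^2$.

By monotonicity, $x_j$ at any counter below $H$ is at most $\underline x_j$ at the next counter. Averaging over $j$'s counter shows that $x_j$ exceeds $\underline x_j$ by at most $1/H$ on average. Given $\omega$, the true prior has density at most $n+1$ with respect to the measure defining $\E_\omega$. A bidder pays at most $2\cdot2^{\ell_j}x_j$. So the winners pay at most
\[
2(n+1)\Big(\frac{nn_0}{n^2}+\frac{Mnn_0}{H}\Big)\le5n_0 .
\]
The extra bidder pays at most $n$. Hence $\odom\le10n_0$.

\emph{Conclusion.} Draw a profile from the prior and run the algorithm on it. This takes at most one more evaluation of $J$ than the algorithm makes queries. The realized revenue lies in $[0,2^{O(n)}]$.

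If $c$ is small enough, property~4 implies that the expected revenues under \textsc{Yes} and \textsc{No} differ by at most $1$. So under \textsc{Yes} the algorithm earns at most $10n_0+1$ on average, while $\odom$ averages at least $nn_0/4$. On some prior the ratio is $O(1/n)=O(1/\log m)$.
\end{proof}

\appendix

\section{Omitted Proof from Section~\ref{sec:revenue}}\label{app:needed}

\begin{proof}[Proof of Proposition~\ref{prop:needed}]
In both examples, all but one or two bidders hold independent uniform bits. To \emph{tilt} an event about the remaining bidders, choose a uniformly random setting $z$ of all bits but the first two. On this event, multiply the probability of each profile whose bits end in $z$ by $1+(-1)^{b_1+b_2}$, where $b_1,b_2$ are the first two bits.

Tilting preserves each bidder's marginal. It changes each belief by $O(2^{-m})$ in total variation, and an evaluation finds $z$ with probability $O(2^{-m})$. So detecting it takes $\Omega(2^m)$ queries. Let $W$ be the event that the bits end in $z$ and $b_1+b_2$ is odd.

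(1) Bidder 1 has value $1$ or $2$ with equal probability, and the bits have value $0$. Without a tilt the bidders are independent and $\oint=1$.

Now tilt the event that her value is $1$. Sell at the reported value, and fine a report of $1$ by $1/\Pr[W]$ on $W$, where the probability is for uniform bits. The low type never pays the fine, and the high type would pay $1$ in expectation. This extracts the full surplus $3/2$.

(2) Let $g=2^{-(m-3)}$, which is the probability of $W$ for uniform bits. The bits have values $0$ and $g$. Bidder 1 has types $A,B$ with values $1$ and $1+g$. Bidder 2 has types $E,C$ with values $2$ and $2+2/g^2$. The pairs $(A,E)$, $(B,E)$ and $(A,C)$ have probabilities $1/2-g^2$, $1/2$ and $g^2$.

Consider the untilted prior, and average allocations over the bits. Let $a,b$ be bidder 1's allocations at $(A,E)$ and $(B,E)$, and let $e_A,e_B$ be bidder 2's. The beliefs of $A$ and $B$ differ by $O(g^2)$, so adding their two incentive constraints gives $a\le b+O(g)$. Type $C$ can report $E$, so her utility is at least $2e_A/g^2$. The revenue is therefore at most
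\[
\frac{a+b}2+(e_A+e_B)+(2-2e_A)+O(g)\le2+b+e_B+O(g)\le3+O(g).
\]

Now tilt the event $(A,E)$, and allocate as follows.
\begin{itemize}
\item At $(A,E)$, sell to bidder 1 at price $1$.
\item At $(A,C)$, sell to bidder 2 at her value.
\item At $(B,E)$, give the item free to bidder 1 on $W$, and otherwise sell to bidder 2 at price $2$.
\item At $(B,C)$, allocate nothing.
\end{itemize}
Type $B$ gets $g(1+g)$ by reporting truthfully and $g$ by lying. Type $A$ gives probability zero to $E$ occurring together with $W$, so she gains nothing by lying. Neither type of bidder 2 gains by lying. The revenue is $7/2-O(g)$.
\end{proof}

\section{Omitted Proof from Section~\ref{sec:dominant}}\label{app:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Rank the bidders by $\|v_{t_i}\|$, breaking ties by index. Call the first one the \emph{leader}, and let $h$ be the second-largest norm. We run one of four mechanisms, chosen uniformly at random.
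\begin{enumerate}
\item[(a)] The leader gets her favorite feasible bundle and pays $h$.
\item[(b)] Run VCG.
\item[(c)] Run VCG with an extra fee. Draw $\kappa$ uniformly from $\{0,\dots,\lceil\log m\rceil\}$. A bidder's fee is $2^{-\kappa}$ times the second-largest norm among the others, or zero if $m=2$. If her VCG utility is below the fee, she gets nothing and pays nothing.
\item[(d)] For each $i$, given $w=t_{-i}$, compute a menu of lotteries over her feasible bundles, with nonnegative prices and an option to take nothing. Choose it to maximize the expected payment, given $w$, from those of her types that would be the leader. Delete all options priced at most $\max_{j\ne i}\|v_{t_j}\|$, and offer her the rest or nothing.
\end{enumerate}
The menu in (d) is the solution of a linear program over the convex hull of feasible bundles. An optimization oracle for a rational polytope gives polynomial-time separation and decomposition into vertices~\cite{GLS88}. So this program can be solved and its lotteries implemented. Only the leader can afford a remaining option, so (d) is feasible. Charging in proportion to realized value makes it ex-post IR. All four mechanisms are DSIC. Write $R_a,\dots,R_d$ for their expected revenues.

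Fix an optimal DSIC mechanism. For each $i$ and $w$ it induces a menu of the kind considered in (d). Deleting the cheap options loses at most $h$ from the leader. So the leader's expected payment is at most $R_d+R_a$.

The other bidders pay at most the maximum welfare achievable without the leader. This equals the VCG revenue plus the VCG utilities of the non-leaders. Each of these utilities is at most $h$. The second-ranked bidder contributes at most $h$, and the utilities below $h/m$ contribute at most $h$ in total.

Every remaining bidder has fee $2^{-\kappa}h$ in (c). For some $\kappa$ this lies between half of her utility and all of it. Therefore
\[
\odom\le3R_a+R_b+2(\lceil\log m\rceil+1)R_c+R_d.\qedhere
\]
\end{proof}

\section{The Guessing Game}\label{app:game}

We prove Proposition~\ref{prop:game} in three steps. We hide a bit in a tree of labels. We then define packing constraints that force the players to decode the tree. Finally we merge these constraints into the single constraint of a guessing game.

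Set
\[
q=2^n,\quad k=\lfloor n/\log^2n\rfloor,\quad\lambda=\lceil3\log n\rceil,\quad L=2^\lambda,\quad R=12n,\quad s=RL/2 .
\]
Let $\F$ be the field with $L$ elements, identified additively with $\F_2^\lambda$. Write $c[p]$ for the $p$-th bit of $c\in\F$. Fix $\alpha_1,\dots,\alpha_s\in\F$ that take each value exactly $R/2$ times.

\subsection{A Tree That Hides Its Root}
Consider the tree of depth $k$ in which each internal vertex has one child for each axis-parallel line of $\Z_q^s$. We give its vertices labels $G(u)\in\F$. The root has label $0$ under \textsc{Yes} and label $1$ under \textsc{No}.

Independently for each internal vertex $u$, choose a uniform $h_u\in\Z_q$. Call a point of $\Z_q^s$ \emph{special} for $u$ if its coordinates sum to $h_u$. Every line contains exactly one special point. Give each special point $P$ an independent uniform mask $a_u(P)\in\F$. The child corresponding to the line through $P$ in direction $i$ gets the label
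\[
a_u(P)+\alpha_iG(u).
\]

\begin{lemma}\label{lem:hide}
An algorithm that reads $Q$ leaf labels distinguishes \textsc{Yes} from \textsc{No} with advantage at most $Q(3/\sqrt q)^k$.
\end{lemma}

\begin{proof}
We simulate an algorithm that reads labels at depth $d+1$ by one that reads labels at depth $d$. Assume that no label is read twice. The simulator draws the numbers $h_u$ itself, together with a table containing an independent uniform answer for each vertex at depth $d+1$.

Suppose that a child of $u$ is requested. If its special point lies on no previously requested child of $u$, answer from the table. Otherwise there is a \emph{collision} at $u$: read $G(u)$, recover the mask from the earlier answer, and answer accordingly. The masks are uniform, so this simulation is exact.

Let $n_u$ be the number of children of $u$ requested. We claim that
\[
\Pr[\text{a collision occurs at }u]\le3\,\E[n_u]/\sqrt q .
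\]
Condition on the depth-$d$ labels and on all randomness except $h_u$. Consider the run in which every child of $u$ is answered from the table. It requests a fixed sequence of lines. The actual run agrees with it until the first collision at $u$. Let $\tau$ be the index of that collision in the sequence, or $\infty$ if there is none.

Two distinct lines share at most one point, so $\Pr[\tau=j]\le(j-1)/q$. For $j\le\sqrt q$ this gives $\Pr[\tau\ge j]\ge1/2$. If the sequence has a $j$-th line, then $\tau\ge j$ implies $n_u\ge j$. Hence
\[
\Pr[\tau=j]\le\frac2{\sqrt q}\Pr[n_u\ge j]\qquad(j\le\sqrt q).
\]
Summing over $j$ gives $\Pr[\tau\le\sqrt q]\le2\,\E[n_u]/\sqrt q$. A later collision requires $n_u>\sqrt q$, which has probability at most $\E[n_u]/\sqrt q$. This proves the claim.

So each simulation multiplies the expected number of labels read by at most $3/\sqrt q$. After $k$ simulations we have an algorithm with the same output distribution that reads the root with probability at most $Q(3/\sqrt q)^k$. Until it does so, its behavior is independent of the root's label.
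\end{proof}

\subsection{Packing Constraints That Decode the Tree}
A player is a triple $g=(I,b,r)$, consisting of an \emph{address} $I\in[s]^k$, a \emph{guess} $b=(b_1,\dots,b_k)\in\F^k$, and a \emph{copy number} $r\in[R]$. We put $b_0=0$. There are $M=s^kL^kR=2^{O(n/\log n)}$ players. Each holds a number $y_g\in\Z_q$.

For a string $B\in[s]^d$ with $d<k$, define a point $P_B(y)\in\Z_q^s$. Its $i$-th coordinate is the sum of $y_g$ over the players whose address begins with $B$ followed by $i$.

An address $I$ and a vector $y$ determine a path $u_0,\dots,u_k$ from the root. The vertex $u_{d+1}$ is the child of $u_d$ given by the line through $P_{I_1\cdots I_d}(y)$ in direction $I_{d+1}$. By induction, $u_d$ is determined by $I_1\cdots I_d$ and by the numbers held by players whose address does \emph{not} begin with this prefix.

Player $(I,b,r)$ \emph{wins} at $y$ if $b_k=G(u_k)$. She is \emph{correct} at $y$ if $b_d=G(u_d)$ for all $1\le d\le k$. Neither property depends on her own number.

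A \emph{slot} $\xi$ specifies:
\begin{itemize}
\item a depth $d\in\{0,\dots,k-1\}$;
\item all entries of an address except entry $d+1$;
\item a copy number;
\item a position $p\in[\lambda]$ and a bit $\kappa$.
\end{itemize}
A player \emph{matches} $\xi$ if her address and copy number agree with it and $b_d[p]=\kappa$. Each player matches exactly $k\lambda$ slots.

The \emph{constraints} are the following sets of players. For each address $I$, the set $C_I$ contains all players with that address. For each slot $\xi$ and each $a,c\in\F$ with $c[p]\ne\kappa$,
\[
C_{\xi,a,c}=\{g\text{ matching }\xi:\ b_{d+1}=a+\alpha_{I_{d+1}}c\}.
\]

A \emph{weighting} is a family $x_g(y)\ge0$ such that $x_g$ does not depend on $y_g$, and $\sum_{g\in C}x_g(y)\le1$ for every constraint $C$ and every $y$. Its value, for uniform $y$, is
\[
s^{-k}\,\E_y\sum_{g\text{ wins at }y}x_g(y).
\]

\begin{lemma}\label{lem:gap}
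Under \textsc{Yes} there is a weighting, supported on correct players, whose expected value is at least $1/2$. Under \textsc{No} every weighting has value at most $1/n^2$.
\end{lemma}

\begin{proof}
\emph{\textsc{Yes}.} Call a point $P$ \emph{crowded} for $u$ if there are $a$ and $c\ne G(u)$ such that, for more than $R$ directions $i$, the line through $P$ in direction $i$ has label $a+\alpha_ic$.

A special point is never crowded. There the equation $a_u(P)+\alpha_iG(u)=a+\alpha_ic$ determines $\alpha_i$, so it holds for exactly $R/2$ directions.

If $P$ is not special, its $s$ lines have distinct special points. Their labels are therefore independent and uniform. For fixed $a$ and $c$, the number of matching directions is binomial with mean $R/2$. By the Chernoff bound and a union bound, $P$ is crowded with probability at most $L^2e^{-R/6}$.

Call an address \emph{safe} at $y$ if, for every $d<k$, the line $u_{d+1}$ on its path contains no point that is crowded for $u_d$. Safety depends only on the path. For fixed $I$ and $y$ it fails with probability at most $kqL^2e^{-2n}\le1/2$.

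Put $x_g(y)=1/R$ if $g$ is correct and her address is safe, and $x_g(y)=0$ otherwise. Each address has exactly $R$ correct players. So the constraints $C_I$ hold, and the expected value is at least $1/2$.

Consider the correct players in $C_{\xi,a,c}$. There is at most one for each value of $I_{d+1}$, and they share a prefix $B$ of length $d$ and the vertex $u_d$. They have $b_d=G(u_d)$; for $d=0$ this holds because the root has label $0$. Since $c[p]\ne\kappa=b_d[p]$, we have $c\ne G(u_d)$.

If there are more than $R$ such players, then $P_B(y)$ is crowded for $u_d$. This point lies on each of their lines $u_{d+1}$, so all of them have weight zero. In either case the constraint holds.

\emph{\textsc{No}.} Call a player \emph{$(d,p)$-wrong} at $y$ if $b_{d+1}=G(u_{d+1})$ and $b_d[p]\ne G(u_d)[p]$. This does not depend on her own number. A winner has $b_k=G(u_k)$ and $b_0\ne G(u_0)$, so she is $(d,p)$-wrong for some $d$ and $p$.

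Fix $d$ and $p$. Partition the players into $s^{k-1}R$ classes according to their copy number and all address entries except entry $d+1$. Fix a class. Its players share a prefix $B$ of length $d$ and a vertex $u=u_d$.

Draw $y$ uniformly, conditioned on $P_B(y)$ being special for $u$. For each player $g$ in the class, $u$ does not depend on $y_g$, and every $y_{-g}$ has exactly one completion satisfying the condition. So $y_{-g}$ is still uniform.

At such a $y$, all $(d,p)$-wrong players of the class lie in one constraint $C_{\xi,a,c}$. It is the one with $a=a_u(P_B(y))$, $c=G(u)$ and $\kappa=1+G(u)[p]$. Their total weight is therefore at most $1$. It follows that, for unconditioned uniform $y$, the expected weight of the $(d,p)$-wrong players of the class is also at most $1$.

Summing over classes and over $(d,p)$, the value is at most
\[
s^{-k}\cdot k\lambda\cdot s^{k-1}R=\frac{2k\lambda}L\le\frac1{n^2}.\qedhere
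\]
\end{proof}

\subsection{Merging the Constraints}
We give the players additional symbols whose sum names the constraint in force. A direct encoding would need too large an alphabet, so we use the linear structure of the constraints.

Let $\mathcal V$ be the vector space over $\F_2$ with one basis vector $e_I$ for each address and one block $\F\times\F\times\F_2$ for each slot. The \emph{parity} of a vector is the sum of its $e_I$-coordinates and the last coordinates of all its blocks. Name the constraints by odd vectors: $\nu(C_I)=e_I$, and $\nu(C_{\xi,a,c})$ is $(a,c,1)$ in block $\xi$.

For $g=(I,b,r)$, let $V_g$ be the direct sum of the span of $e_I$ and, in each block $\xi$ that $g$ matches, the subspace
\[
\{(a,c,\tau):\ a+\alpha_{I_{d+1}}c=\tau b_{d+1},\ \ c[p]=\tau(1+\kappa)\}.
\]
Each of these subspaces has dimension $\lambda$. So the subspace $V_g^0$ of even vectors in $V_g$ has dimension $k\lambda^2=O(n)$. Two facts follow.
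\begin{enumerate}
\item[(F1)] $\nu(C)\in V_g$ if and only if $g\in C$.
\item[(F2)] For every odd vector $\nu$, the set $\{g:\nu\in V_g\}$ is contained in a constraint.
\end{enumerate}
The first holds by definition. For the second, $\nu$ has an odd component, of the form $e_I$ or $(a,c,1)$. If $\nu\in V_g$, this component lies in $V_g$ too. It is then the name of a constraint containing $g$.

Let $\Omega_g=\Z_q\times V_g^0$, and write $\omega_g=(y_g,z_g)$. Fix an address $I_0$ and put
\[
\nu(z)=e_{I_0}+\sum_gz_g .
\]
This vector is always odd. Call $z_{-g}$ \emph{live} if $\nu(z)\in V_g$; this does not depend on $z_g$. If $z_{-g}$ is live and $g\in C$, then exactly one $z_g$ gives $\nu(z)=\nu(C)$.

The name of every nonempty constraint is attained by some $z$. Indeed, if two constraints share a player $g$, their names differ by an element of $V_g^0$. Every nonempty constraint meets some $C_I$. And if $I$ and $I'$ differ in one entry, some $C_{\xi,a,c}$ meets both $C_I$ and $C_{I'}$. This gives a third fact.
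\begin{enumerate}
\item[(F3)] If $g\in C$ and $z$ is uniform subject to $\nu(z)=\nu(C)$, then $z_{-g}$ is uniform among the live values.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:game}]
Let $\mu$ choose $I$ and $y$ uniformly, and then choose $z$ uniformly subject to $\nu(z)=e_I$. Let $J(\omega)$ be the set of players with address $I$ who win at $y$. It always has $L^{k-1}R$ members, which is property~1. It is determined by one leaf label, so Lemma~\ref{lem:hide} gives property~4.

Under \textsc{Yes}, take the weighting $x$ from Lemma~\ref{lem:gap}. Put $f_g=x_g(y)$ if $z_{-g}$ is live, and $f_g=0$ otherwise. By (F2) this is a strategy, and by (F1) it has the same value as $x$.

Suppose that $f_g>0$. Since $z_{-g}$ is live, some point in the support extends $\omega_{-g}$. Every such point has $\nu(z)=e_I$, where $I$ is the address of $g$. The leaf on the path of $I$ does not depend on $y_g$, so all these points have the same winners. They include $g$, because $g$ is correct. Thus $f$ is informed, which proves property~2.

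Under \textsc{No}, let $f$ be any strategy. Let $x_g(y)$ be the average of $f_g(y_{-g},z_{-g})$ over live $z_{-g}$. Average the inequality $\sum_gf_g\le1$ over all $z$ with $\nu(z)=\nu(C)$. By (F3), this gives $\sum_{g\in C}x_g(y)\le1$. So $x$ is a weighting. Applying (F3) to the constraints $C_I$ shows that $x$ and $f$ have the same value. Lemma~\ref{lem:gap} now gives property~3.
\end{proof}

\end{document}
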